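\documentclass{article}
\usepackage[height=8.6in,width=6.1in]{geometry}
\usepackage[sort,numbers]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kron}{\otimes}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\frob}[1]{\|{#1}\|_{\mathrm{F}}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\trace}{tr}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Diag}{Diag}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

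\begin{document}
\title{Operator scaling and log-determinant geometric optimisation\\ in strongly polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the geodesically convex cost $\log\det(\sum_{i=1}^m A_iXA_i^*)-\log\det X$ on $n\times n$ Hermitian positive definite (HPD) matrices. Minimising it is the \emph{operator scaling} problem, which contains scatter estimation for several elliptical families and for matrix normal models. The operation counts of known algorithms grow with the conditioning or the bit length of the data. We remove this dependence. Our algorithm is deterministic, and it either finds an $\eps$-minimiser or reports that the cost is unbounded below. It uses $\poly(n,m,\log(1/\eps))$ arithmetic operations on numbers of polynomial length. To our knowledge, strongly polynomial algorithms were previously available only for the special cases of matrix and frame scaling. The main ingredient is a determinantal formula that gives the optimal value up to an additive error depending only on $n$ and $m$.
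\end{abstract}

\section{Introduction}
Many nonconvex problems over the cone $\pp_n$ of HPD matrices are geodesically convex (g-convex). Sra and Hosseini~\cite{sh} gave rules for building g-convex costs out of positive linear maps, and they minimised several such costs by fixed-point iteration. A basic product of their rules is
\begin{equation}
\label{eq.f}
f_A(X):=\log\det\Phi_A(X)-\log\det X,\qquad \Phi_A(X):=\sum\nolimits_{i=1}^mA_iXA_i^*,
\end{equation}
where $A=(A_1,\ldots,A_m)$ is a tuple of $n\times n$ matrices. The number $\capa(A):=\inf_{X\succ0}e^{f_A(X)}$ is the \emph{capacity} of Gurvits~\cite{gurvits}.

The speed of a fixed-point iteration is governed by a contraction factor, which varies with the problem~\cite[\S4.2]{sh}. It is natural to ask whether the data need to affect the amount of work at all. For~\eqref{eq.f} they do not.

\begin{theorem}
\label{thm.main}
There is a deterministic algorithm that takes $A_1,\ldots,A_m\in\mathbb{Q}(\mathrm{i})^{n\times n}$ and a rational $\eps\in(0,1/2]$, and either reports correctly that $\capa(A)=0$ or returns $X\in\pp_n$ with
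\[f_A(X)\le\log\capa(A)+\eps.\]
It performs $\poly(n,m,\log(1/\eps))$ operations $+,-,\times,/$ and comparisons. Every number it computes has bit length polynomial in the length of the input.
\end{theorem}

Thus the algorithm is \emph{strongly polynomial} in the sense of~\cite{gls}. It rests on a structural result. For a tuple $Y=(Y_1,\ldots,Y_m)$ of $k\times k$ matrices, write
\[M_A(Y):=\sum\nolimits_iA_i\kron Y_i,\qquad \norm{Y}:=\max\nolimits_i\norm{Y_i},\]
where $\norm{\cdot}$ is the operator norm. We call $k$ the \emph{size} of $Y$, and we put $k_0:=n^7+1$.

\begin{theorem}
\label{thm.det}
There is a polynomial $\gamma_0(n,m)$ such that, for every complex tuple $A$,
\[e^{-\gamma_0}\capa(A)^{k_0/2}\ \le\ \max_{\norm{Y}\le1}|\det M_A(Y)|\ \le\ (mn)^{nk_0/2}\capa(A)^{k_0/2},\]
where $Y$ ranges over tuples of size $k_0$.
\end{theorem}

\subsection*{Motivation}
Problem~\eqref{eq.f} is a central case of g-convex optimisation. It underlies noncommutative identity testing~\cite{ggow}, Brascamp--Lieb inequalities~\cite{bl}, Tyler's estimator~\cite{fm} and matrix normal models~\cite{akrs}. For integer data of $b$ bits, Garg et al.~\cite{ggow} bounded the running time of Gurvits' fixed-point iteration by $\poly(n,m,b,1/\eps)$. Allen-Zhu et al.~\cite{aglow} reached $\poly(n,m,b,\log(1/\eps))$. The second-order and interior-point methods of~\cite{bfgoww,hnw} also need more iterations as the data become worse conditioned.

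Geometry makes this dependence hard to remove. A near-minimiser can lie arbitrarily far from the starting point. In negative curvature, both the cost of black-box methods~\cite{cb} and the parameters of self-concordant barriers~\cite{cnw} must grow polynomially with this distance.

Two special cases have strongly polynomial algorithms. Linial, Samorodnitsky and Wigderson~\cite{lsw} treated matrix scaling. Diakonikolas, Tzamos and Kane~\cite{dtk} treated frame scaling with a randomised algorithm, and Dadush and Ramachandran~\cite{dr} gave a deterministic one with logarithmic dependence on $1/\eps$. In both cases one can optimise over diagonal matrices. In~\eqref{eq.f} the eigenvectors of $X$ must be found as well, and we know of no earlier strongly polynomial algorithm for it, even a randomised one.

Our method draws on the algebraic side of the subject. Derksen and Makam~\cite{dm} and Ivanyos, Qiao and Subrahmanyam~\cite{iqs17,iqs18} proved that if $M_A(Y)$ is invertible for some $Y$, then this happens at a size linear in $n$. Theorem~\ref{thm.det} is a quantitative version of that statement, at a larger size and with no integrality assumption. The use of larger sizes (``blow-ups'') and of clock and shift matrices comes from~\cite{iqs17}, and Lemma~\ref{lem.reg} is a metric analogue of the regularity lemma there. For related problems over fields of rational functions, see~\cite{hirai,hi}.

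\subsection*{Outline}
Section~\ref{sec.pw} introduces a primal and a dual certificate, called a \emph{witness} and a \emph{preconditioner}, and converts the first into the second. Section~\ref{sec.reg} proves the regularity lemma. Section~\ref{sec.local} uses it in a local search that proves Theorem~\ref{thm.det} and converts preconditioners back into witnesses. Section~\ref{sec.alg} inserts the rows of $A$ one at a time and proves Theorem~\ref{thm.main}. Section~\ref{sec.app} treats general log-determinant costs and elliptical distributions.

\section{Preconditioners and witnesses}
\label{sec.pw}
We use two conventions throughout. First, $C$ denotes a quantity $e^{p}$, where $p$ is a universal polynomial in the integer parameters of the statement at hand, such as $n,m,k,\gamma$. It may change from line to line, but it never depends on the entries of a matrix. Second, \emph{efficiently} means with a number of arithmetic operations and comparisons that is polynomial in those parameters, on numbers of polynomial bit length.

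Gaussian elimination is efficient in this sense~\cite{edmonds}. So is rounding a number of modulus at most $1$ to polynomially many bits, by binary search.

\subsection{Capacity and determinants}
Write $\frob{A}^2:=\sum_i\frob{A_i}^2$. For invertible $L,R$, the tuple $LAR:=(LA_iR)_i$ is a \emph{scaling} of $A$. Directly from~\eqref{eq.f},
\begin{equation}
\label{eq.inv}
f_{LAR}(X)=f_A(RXR^*)+\log|\det LR|^2,\qquad \capa(LAR)=|\det LR|^2\capa(A).
\end{equation}
The AM--GM inequality, applied to the eigenvalues of $L\Phi_A(RR^*)L^*$, gives
\begin{equation}
\label{eq.amgm}
n\capa(A)^{1/n}=\inf\{\frob{LAR}^2 : |\det LR|=1\}.
\end{equation}
In particular, $\frob{A}\le1$ implies $\capa(A)\le1$. Also, a tuple of positive capacity has a scaling of norm $1$ and capacity at least $(2n)^{-n}$. We call such a scaling \emph{balanced}.

Let $Y$ have size $k$. Then $M_{LAR}(Y)=(L\kron I)M_A(Y)(R\kron I)$ and $\norm{M_A(Y)}\le\sqrt m\,\frob{A}\norm{Y}$. With~\eqref{eq.amgm} these yield
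\begin{equation}
\label{eq.up}
|\det M_A(Y)|\le(mn\norm{Y}^2)^{nk/2}\capa(A)^{k/2},
\end{equation}
which is the upper bound in Theorem~\ref{thm.det}.

\begin{defn}
A pair $(L,R)$ is a \emph{$\gamma$-preconditioner} for $A$ if $\frob{LAR}\le1$ and $\capa(LAR)\ge e^{-\gamma}$. A tuple $Y$ of size $k$ is a \emph{$\gamma$-witness} for $A$ if $\norm{Y}\le1$ and
\[|\det M_A(Y)|\ge e^{-\gamma}\capa(A)^{k/2}>0.\]
\end{defn}
A witness for $A$ is a witness for every scaling of $A$, with the same $\gamma$.

\begin{example}
Suppose that each $A_i$ has one nonzero entry, so that $A$ describes a weighted bipartite graph. A perfect matching of nearly maximal product then gives a witness, and dual potentials give a preconditioner. In this picture, Section~\ref{sec.local} cancels cycles and Section~\ref{sec.alg} is the Hungarian method~\cite{kuhn}.
\end{example}

\begin{lemma}
\label{lem.wit}
Let $Y$ be a $\gamma$-witness of size $k$ for $A$.
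\begin{enumerate}
\item[(i)] If $A'$ is a balanced scaling of $A$, then $\norm{M_{A'}(Y)^{-1}}\le C$.
\item[(ii)] Every $Y'$ with $\norm{Y'}\le1$ and $\norm{Y'-Y}\le1/C$ is a $(\gamma+1)$-witness.
\end{enumerate}
\end{lemma}
\begin{proof}
The matrix $M_{A'}(Y)$ has norm at most $\sqrt m$ and determinant of modulus at least $1/C$, which gives (i). By~\eqref{eq.up} and Cauchy's estimate, $\det M_A(\cdot)$ has Lipschitz constant $C\capa(A)^{k/2}$ on the unit ball, which gives (ii).
\end{proof}

The next lemma lets us round a tuple without lowering its capacity much. An \emph{$(\eta,\delta)$-rounding} of $A$ is a tuple $\hat A$ that consists of $\tilde A_1,\ldots,\tilde A_m$ with $\frob{\tilde A-A}\le\delta$, together with the $n^2$ matrices $\eta e_ae_b^*$.

\begin{lemma}
\label{lem.round}
If $\hat A$ is an $(\eta,\delta)$-rounding of $A$, then $f_A\le f_{\hat A}+n\delta^2/\eta^2$.
\end{lemma}
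\begin{proof}
We have $\Phi_{\hat A}(X)=\Phi_{\tilde A}(X)+\eta^2(\trace X)I$. For a unit vector $y$, the triangle and Cauchy--Schwarz inequalities give
\[(y^*\Phi_A(X)y)^{1/2}\le(y^*\Phi_{\tilde A}(X)y)^{1/2}+\delta(\trace X)^{1/2}\le(1+\delta^2/\eta^2)^{1/2}(y^*\Phi_{\hat A}(X)y)^{1/2}.\]
Hence $\Phi_A(X)\preceq(1+\delta^2/\eta^2)\Phi_{\hat A}(X)$. Take determinants.
\end{proof}

\subsection{From a witness to a preconditioner}
We need two standard tools.

\emph{Spanners} (cf.~\cite{ak}). From any list of vectors in $\C^d$ we can efficiently select a linearly independent sublist that expresses every vector of the list with coefficients of modulus at most $2^d$. Indeed, run Gaussian elimination on the matrix whose columns are the vectors, pivoting on an entry of largest modulus in the current row. The normalised pivot rows have entries of modulus at most $1$ and are unit triangular on the pivot columns, so back substitution gives the bound. We call the sublist a \emph{spanner}.

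\emph{Grids.} Let $q(x,y)$ have degree at most $\Delta$ in each variable, and put $\Gc_\Delta:=\{0,1/\Delta,\ldots,1\}^2$. Lagrange interpolation gives
\begin{equation}
\label{eq.grid}
\max_{|x|,|y|\le1}|q(x,y)|\le(4e)^{2\Delta}\max_{\Gc_\Delta}|q|.
\end{equation}
The left side also bounds every coefficient of $q$.

The following lemma builds a norm from matrix products, as in Rota and Strang~\cite{rs}. The Cayley--Hamilton theorem limits the length of the products.

\begin{lemma}
\label{lem.bal}
Suppose that the columns of the $A_i$ span $\C^n$. Let $F_1,\ldots,F_p\in\C^{n\times n}$, and suppose that the linear map
\[\Psi(X):=\sum\nolimits_{a,i}(F_aA_i)X(F_aA_i)^*\]
has spectral radius at most $e^\gamma$. Then we can efficiently compute invertible $L,R$ with $\frob{LAR}\le1$ and $\norm{R^{-1}F_aL^{-1}}\le C$ for all $a$.
\end{lemma}
\begin{proof}
Let $d=n^2$, $Q_t=\sum_{s=0}^t\Psi^s(I)$ and $Q=Q_{d-1}$. The characteristic polynomial of $\Psi$ is real, and the moduli of its coefficients sum to at most $(1+e^\gamma)^d$. By Cayley--Hamilton, $\Psi^d(I)\preceq CQ$. Hence $\Psi(Q)\preceq CQ$.

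Put $R_0=I$. Let the columns of $R_{t+1}$ be a spanner of the columns of $I$ and of all the matrices $F_aA_iR_t$. Since $Q_{t+1}=I+\Psi(Q_t)$, induction gives
\[R_tR_t^*\preceq Q_t\preceq\kappa^tR_tR_t^*,\qquad\kappa=n^2(pm+1)4^n.\]
For $R=R_{d-1}$ we obtain $\Psi(RR^*)\preceq CRR^*$, and therefore $\norm{R^{-1}F_aA_iR}\le C$.

Let the columns of $L^{-1}$ be a spanner of the columns of the matrices $A_iR$. Then $LAR$ has entries of modulus at most $2^n$. Each column of $R^{-1}F_aL^{-1}$ is a column of some $R^{-1}F_aA_iR$, so it has norm at most $C$. Finally, divide $L$ by $2^nnm$. Every selected vector is a column of a product of at most $2d$ given matrices, so bit lengths stay polynomial.
\end{proof}

\begin{prop}
\label{prop.w2p}
From a $\gamma$-witness of size $k$ for $A$, we can efficiently compute a $\gamma'$-preconditioner for $A$ with $\gamma'=\poly(n,m,k,\gamma)$.
\end{prop}
\begin{proof}
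Write $M_A(Y)^{-1}=\sum_{v,u}N_{vu}\kron e_ve_u^*$, and take the blocks $N_{vu}$ as the matrices $F_a$. Scaling $A$ conjugates all the products $N_{vu}A_i$ by one matrix, so it does not change the spectrum of $\Psi$. Computed in a balanced scaling, the spectral radius is at most $C$ by Lemma~\ref{lem.wit}(i).

Lemma~\ref{lem.bal} now gives $L,R$ with $\frob{LAR}\le1$ and $\norm{M_{LAR}(Y)^{-1}}\le C$. Thus $|\det M_{LAR}(Y)|\ge1/C$, and~\eqref{eq.up} gives $\capa(LAR)\ge1/C$.
\end{proof}

\section{A regularity lemma for singular values}
\label{sec.reg}
Let $\zeta=e^{2\pi\mathrm{i}/k}$, and let $U,V$ be the $k\times k$ clock and shift matrices, with $UV=\zeta VU$. The unitaries $U^aV^b$, $0\le a,b<k$, form an orthogonal basis of $\C^{k\times k}$. Given a tuple with $Y_i=\sum_{a,b}y_{iab}U^aV^b$, define its \emph{twist} by
\[Y_i(z,w):=\sum\nolimits_{a,b}y_{iab}z^aw^bU^aV^b.\]
Then $Y(1,1)=Y$, and $\norm{Y(z,w)}\le k^2\norm{Y}$ for $|z|,|w|\le1$.

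Call a matrix polynomial $P(z,w)$ on $\C^s\kron\C^k$ \emph{covariant} if
\[P(\zeta z,w)=(I\kron V)^{-1}P(z,w)(I\kron V),\qquad P(z,\zeta w)=(I\kron U)P(z,w)(I\kron U)^{-1}.\]
For example, $M_A(Y(z,w))$ is covariant. The lemma says, roughly, that the singular values of a covariant polynomial come in clusters of $k$.

\begin{lemma}
\label{lem.reg}
Let $P$ be covariant and of degree at most $\Delta$ in each variable. Put $\omega_0=1$ and $\omega_r:=\max_{|z|,|w|\le1}\norm{\wedge^rP(z,w)}$. If $0<r<sk$ and $k$ does not divide $r$, then
\begin{equation}
\label{eq.reg}
\omega_r^2\le C\,\omega_{r-1}\omega_{r+1},\qquad C=e^{\poly(s,k,\Delta)}.
\end{equation}
Consequently, if $r=(s-1)k+1$ and $\omega_r>0$, then
\begin{equation}
\label{eq.reg2}
\max_{|z|,|w|\le1}|\det P(z,w)|\ge C^{-1}\omega_r\,(\omega_r/\omega_{r-1})^{k-1}.
\end{equation}
\end{lemma}
\begin{proof}
Assume $\omega_r>0$. We first find a torus on which a single monomial dominates
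\[\wedge^rP=\sum\nolimits_{a,b\le r\Delta}G_{ab}z^aw^b.\]
Let $g=(r\Delta+1)^2$ and $\theta=100g$. On the torus $|z|=\theta^{-j}$, $|w|=\theta^{-j(r\Delta+1)}$, the term indexed by $(a,b)$ has norm $\norm{G_{ab}}\theta^{-j\ell}$. Here the exponents $\ell=a+(r\Delta+1)b$ are distinct and lie in $\{0,\ldots,g-1\}$.

Break ties in favour of the smaller exponent. The exponent of the largest term is then nonincreasing in $j$, so it is constant on three consecutive values of $j\in\{0,\ldots,2g\}$. Let $\mathbb{T}$ be the torus for the middle value. Comparison with the two neighbouring tori shows that on $\mathbb{T}$ every other term is at most $1/\theta$ times the largest. The largest term has norm $\mu\ge\theta^{-2g^2}\omega_r/g$. Therefore, on $\mathbb{T}$,
\[\wedge^rP(z,w)=\mu\,\phi(z,w)\,G(z,w),\qquad|\phi|=1,\qquad\norm{G(z,w)-G_0}\le0.01,\]
where $\phi$ is a scalar and $G_0$ is a constant matrix of norm $1$.

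Suppose that $\omega_{r-1}\omega_{r+1}\le0.01(\mu/2)^2$. Then the singular values of $P$ on $\mathbb{T}$ satisfy
\[\frac{\sigma_{r+1}}{\sigma_r}=\frac{\norm{\wedge^{r-1}P}\,\norm{\wedge^{r+1}P}}{\norm{\wedge^rP}^2}\le0.01.\]
This ratio also equals $\sigma_2(G)/\sigma_1(G)$. Let $\Pi$ be the projector onto the top $r$ right singular vectors of $P$. Their wedge product $\xi$ is the top right singular vector of $G$.

Take two points of $\mathbb{T}$, with data $G,\Pi,\xi$ and $G',\Pi',\xi'$. Then
\[0.97^2\le\norm{G'\xi}^2\le1.01^2\bigl(|\langle\xi,\xi'\rangle|^2+0.01^2\bigr),\]
so $|\langle\xi,\xi'\rangle|^2\ge0.9$. The number $|\langle\xi,\xi'\rangle|$ is the product of the cosines of the principal angles between the two subspaces. Hence $\norm{\Pi-\Pi'}\le\sqrt{0.1}<1/2$.

The torus is invariant under multiplying either coordinate by $\zeta$. By covariance, $\norm{h\Pi h^*-\Pi}<1/2$ for every $h=I\kron U^aV^b$. The average of $h\Pi h^*$ over these $h$ has the form $\Pi_0\kron I_k$. It lies at distance less than $1/2$ from $\Pi$, so it has exactly $r$ eigenvalues above $1/2$. Thus $k$ divides $r$, a contradiction. This proves~\eqref{eq.reg}.

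For~\eqref{eq.reg2}, apply~\eqref{eq.reg} at the indices $(s-1)k+1,\ldots,sk-1$. Each ratio $\omega_{j+1}/\omega_j$ is then at least $1/C$ times the preceding one. Multiply the ratios.
\end{proof}

\section{Local search for witnesses}
\label{sec.local}
We now show that $|\det M_A(Y)|$ has no poor approximate local maxima at size $k_0$, for a suitable set of moves.

\begin{prop}
\label{prop.local}
There is a polynomial $\gamma_1(n,m)$ with the following property. Let $Y$ have size $k_0$, with $\norm{Y}\le1$ and $\det M_A(Y)\ne0$. Then there is a list of $\poly(n,m)$ candidates $Y'$ of size $k_0$, with $\norm{Y'}\le1$, such that either
\begin{enumerate}
\item[(i)] some candidate satisfies $|\det M_A(Y')|\ge4|\det M_A(Y)|$, or
\item[(ii)] $Y$ is a $\gamma_1$-witness.
\end{enumerate}
For rational $A$ and $Y$, the candidates can be computed to any given number of bits in polynomial time.
\end{prop}
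\begin{proof}
Put $k=k_0$, $d=n^2$ and $N=M_A(Y)^{-1}$. For $v,u\in\C^k$, write $N(v,u):=(I\kron v)^*N(I\kron u)$, an $n\times n$ matrix.

\emph{Step 1: a triangular family of blocks.} Start with $\Pi_1=I_k$. For $j=1,\ldots,d$, let $\Sc_j$ be a spanner of the matrices $N(e_v,\Pi_je_u)$, $1\le v,u\le k$, viewed as vectors in $\C^d$. Let $\Pi_{j+1}$ be the orthogonal projector onto
\[\{u\in\C^k: N(e_v,u)=0\text{ for every index }v\text{ used in }\Sc_1,\ldots,\Sc_j\}.\]
Each level uses at most $d$ indices, and each index imposes $d$ linear conditions. So $\Pi:=\Pi_{d+1}$ has corank at most $d^3=n^6$. Put $\hat N=N(I\kron\Pi)$. Then
\begin{equation}
\label{eq.rank}
\operatorname{rank}(N-\hat N)\le n^7=k-1.
\end{equation}
Since $\Pi=\Pi_j\Pi$, each block $\hat N_{vu}=N(e_v,\Pi e_u)$ is a combination of the elements of $\Sc_j$ with coefficients of modulus at most $k2^d$. This holds for \emph{every} $j\le d$.

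\emph{Step 2: moves along cycles.} Fix $t\le d$. A \emph{cycle} of length $t$ is a product
\[W=F_1A_{i_1}F_2A_{i_2}\cdots F_tA_{i_t},\qquad F_j=N(v_j,u_j)\in\Sc_j.\]
Here $\norm{v_j}=1$ and $\norm{u_j}\le1$, and $N(v_i,u_j)=0$ for $j>i$ by construction.

Put $v_{t+1}=v_1$, $z_1=\cdots=z_{t-1}=x$ and $z_t=y$. Define a tuple $Z=Z(x,y)$ by
\[Z_i=\sum\nolimits_{j:\,i_j=i}z_ju_jv_{j+1}^*.\]
Sylvester's determinant identity gives
\[q(x,y):=\frac{\det M_A(Y+Z)}{\det M_A(Y)}=\det(I+G).\]
The matrix $G$ has $t\times t$ blocks, and its block in position $(i,j+1)$ is $z_jN(v_i,u_j)A_{i_j}$. The index $t+1$ is read as $1$.

Expand $\log\det(I+G)$ as a sum over closed walks on $\{1,\ldots,t\}$. By triangularity, a step raises the index by at most one. The only step carrying $y$ goes from $t$ to $1$. A closed walk that uses $y$ once therefore uses $x$ at least $t-1$ times, with equality only for the walk $1\to2\to\cdots\to t\to1$ and its rotations. As $q(0,0)=1$, the coefficient of $x^{t-1}y$ in $q$ is $(-1)^{t-1}\trace W$.

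Let $\Psi_j(X)=\sum_{F\in\Sc_j}\sum_i(FA_i)X(FA_i)^*$. The map $X\mapsto WXW^*$ has trace $|\trace W|^2$, so
\[\sum\nolimits_W|\trace W|^2=\trace(\Psi_1\Psi_2\cdots\Psi_t),\]
where the sum is over cycles of length $t$. The same formula evaluates the partial sum when some initial factors of $W$ are fixed. Fixing the factors greedily, we find a cycle $W_t$ whose $|\trace W_t|^2$ is at least $(dm)^{-t}$ times the full sum.

\emph{Step 3: the list.} The candidates are of two kinds:
\begin{itemize}
\item $(Y+Z(x,y))/(1+d)$, built from $W_t$, for $t\le d$ and $(x,y)\in\Gc_{nd}$;
\item the twists $Y(z,w)/k^2$, for $(z,w)\in\Gc_{nk^2}$.
\end{itemize}
All have norm at most $1$. Each $\Pi_j$ projects onto the kernel of a matrix formed from entries of $N$, so bit lengths do not compound from one level to the next. The list is thus computable as claimed.

\emph{Step 4: if no candidate improves.} Suppose that (i) fails. The first kind of candidate and~\eqref{eq.grid} give $|\trace W_t|\le C$. Hence $|\trace W|\le C$ for every cycle of length at most $d$. Define
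\[\hat\Psi(X)=\sum\nolimits_{v,u,i}(\hat N_{vu}A_i)X(\hat N_{vu}A_i)^*.\]
In a product of $t\le d$ factors $\hat N_{vu}A_i$, expand the $j$th block in terms of $\Sc_j$, as Step~1 allows. This shows that $\trace\hat\Psi^t\le C$ for all $t\le d$. The map $\hat\Psi$ acts on a space of dimension $d$, so Newton's identities bound its spectral radius by $C$.

Apply Lemma~\ref{lem.bal} to the blocks $\hat N_{vu}$. It gives a scaling $A'=LAR$ with $\frob{A'}\le1$ and
\[\norm{(R^{-1}\kron I)\hat N(L^{-1}\kron I)}\le C.\]
By~\eqref{eq.rank}, $M_{A'}(Y)^{-1}$ has at most $k-1$ singular values above $C$. So $M_{A'}(Y)$ has at least $r=(n-1)k+1$ singular values that are at least $1/C$.

For $P(z,w)=M_{A'}(Y(z,w))$ we thus have $\omega_r\ge1/C$ and $\omega_{r-1}\le C$. By~\eqref{eq.reg2} and~\eqref{eq.grid}, some candidate $Y'$ of the second kind satisfies
\[|\det M_{A'}(Y')|\ge1/C\ge\capa(A')^{k/2}/C.\]
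The inequality between the outer terms is invariant under scaling, so it holds for $A$ too. Since (i) fails, $|\det M_A(Y)|\ge\capa(A)^{k/2}/(4C)$. The capacity is positive by~\eqref{eq.up}, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.det}]
Let $A_\eta$ be the $(\eta,0)$-rounding of $A$, so that $\capa(A_\eta)\ge\capa(A)$. Some tuple of norm $1$ has $M_{A_\eta}(Y)=\eta I$. Hence a maximiser of $|\det M_{A_\eta}(Y)|$ over the unit ball has nonzero determinant. By Proposition~\ref{prop.local} it is a $\gamma_1(n,m+n^2)$-witness. Let $\eta\to0$.
\end{proof}

The next result resets the quality of our certificates. Its running time depends on $\gamma$, but the quality of its output does not.

\begin{prop}
\label{prop.p2w}
There is a polynomial $\gamma_2(n,m)$ such that, from a $\gamma$-preconditioner for $A$, we can efficiently compute a $\gamma_2$-witness of size $k_0$ whose entries have $\poly(n,m)$ bits.
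\end{prop}
\begin{proof}
Let $A'=LAR$, $k=k_0$ and $\eta=2^{-p}$, where $p=\poly(n,m,\gamma)$ is fixed below. Compute an $(\eta,\eta/n)$-rounding $\hat A$ of $A'$ whose entries have $O(p)$ bits. By Lemma~\ref{lem.round}, $\capa(\hat A)\ge\capa(A')/e$.

Start from a tuple $Y$ of norm $1$ with $M_{\hat A}(Y)=\eta I$. Compute the candidates of Proposition~\ref{prop.local} for $\hat A$. Round them, inside the unit ball, to $\poly(n,m,p)$ bits, so that each determinant changes by at most $\eta^{nk}$. If a rounded candidate at least doubles $|\det M_{\hat A}(Y)|$, move to it and repeat. Otherwise stop.

The determinant starts at $\eta^{nk}$ and is bounded by $e^{\poly(n,m)}$, so there are polynomially many moves. All of this is an ordinary polynomial-time computation on numbers of $\poly(n,m,p)$ bits.

At termination no exact candidate gains a factor $4$. With $\gamma_1=\gamma_1(n,m+n^2)$, it follows that
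\[|\det M_{\hat A}(Y)|\ge e^{-\gamma_1-k/2}\capa(A')^{k/2}\ge e^{-\gamma_1-k(1+\gamma)/2}.\]
Discard the last $n^2$ components of $Y$ and replace $\hat A$ by $A'$. This changes the determinant by at most $\eta e^{\poly(n,m)}$, which is at most half of it for a suitable polynomial $p$. We obtain a $(\gamma_1+k)$-witness for $A'$, and hence for $A$. Finally, round it using Lemma~\ref{lem.wit}(ii).
\end{proof}

\section{A strongly polynomial algorithm}
\label{sec.alg}
Local search alone is not strongly polynomial, because the initial determinant can be arbitrarily far below the maximum. We therefore move from a trivial tuple to $A$ in $n$ steps, changing one row at each step.

\subsection{Replacing one row}
Replacing a row may change the capacity by an arbitrarily large factor. We estimate this factor from the Taylor coefficients of a single rational matrix function. The search among these coefficients is in the spirit of the identity test of Raz and Shpilka~\cite{raz}.

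\begin{prop}
\label{prop.row}
Let $Y$ be a $\gamma$-witness of size $k=k_0$ for a tuple $B$. Let $B'$ arise by replacing row $j$ of each $B_i$ with an arbitrary row vector $c_i^*$. Then we can efficiently do one of two things:
\begin{enumerate}
\item[(i)] report correctly that $\capa(B')=0$; or
\item[(ii)] compute a $\gamma'$-witness for $B'$, where $\gamma'$, the size of the witness and the bit length of its entries are all $\poly(n,m,\gamma)$.
\end{enumerate}
\end{prop}
\begin{proof}
For a tuple $Y'$ of any size, put $H(Y')=\sum_ic_i^*\kron Y_i'$. When $M_B(Y')$ is invertible, Sylvester's identity gives
\begin{equation}
\label{eq.schur}
\det M_{B'}(Y')=\det M_B(Y')\det S(Y'),\qquad S(Y'):=H(Y')M_B(Y')^{-1}(e_j\kron I).
\end{equation}

\emph{Step 1: Taylor coefficients.} Let $N=M_B(Y)^{-1}$ and $J=N(e_j\kron I_k)$. For each of the $mk^2$ letters $a=(i,u,v)$, put
\[T_a=-N(B_i\kron e_ue_v^*),\qquad O_a=H(Y)T_a+c_i^*\kron e_ue_v^*.\]
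Given $q\times q$ matrices $Z_a$, form the tuple $Z_i=\sum_{u,v}e_ue_v^*\kron Z_{(i,u,v)}$. For a word $\alpha=a_1\cdots a_t$, write $Z_\alpha=Z_{a_1}\cdots Z_{a_t}$. The Neumann series gives
\begin{equation}
\label{eq.series}
S(Y\kron I_q+Z)=\sum\nolimits_\alpha S_\alpha\kron Z_\alpha,
\end{equation}
where $S_\emptyset=H(Y)J$ and $S_{a_1\cdots a_t}=O_{a_1}T_{a_2}\cdots T_{a_t}J$.

By Lemma~\ref{lem.wit}(i), the $T_a$ are simultaneously similar to matrices of norm at most $C$. So~\eqref{eq.series} is valid for $q=1$ and $\norm{Z}\le1/C$. Moreover, the map $\Psi(X)=\sum_aT_aXT_a^*$ has spectral radius at most $C$.

Put $s_t=\sum_{|\alpha|=t}\frob{S_\alpha}^2$. For $t\ge1$,
\[s_t=\sum\nolimits_a\trace\bigl(O_a\Psi^{t-1}(JJ^*)O_a^*\bigr).\]
We compute $s:=\max\{s_t:0\le t\le(nk)^2\}$ efficiently from this formula. By Cayley--Hamilton, $(s_t)_{t\ge1}$ obeys a linear recurrence of order $(nk)^2$ with coefficients of modulus at most $C$. Hence $s_t\le C^ts$ for all $t$.

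\emph{Step 2: an upper bound on the new capacity.} Take $q=1$. By the Cauchy--Schwarz inequality and Step~1, $\norm{S(Y+Z)}\le2\sqrt s$ whenever $\norm{Z}\le1/C$. On this small ball, \eqref{eq.schur} and~\eqref{eq.up} give
\[|\det M_{B'}(Y+Z)|\le C(s\capa(B))^{k/2}.\]
A polynomial of degree at most $nk$ in one variable grows by a factor at most $\rho^{-nk}$ from the disc of radius $\rho<1$ to the unit disc. Applying this on complex lines through $Y$ extends the bound to all tuples of norm at most $1$, with a larger $C$. Theorem~\ref{thm.det} now yields
\begin{equation}
\label{eq.newcap}
\capa(B')\le Cs\capa(B).
\end{equation}
If $s=0$, we report that $\capa(B')=0$. From now on assume $s>0$.

\emph{Step 3: realising one coefficient.} Choose $t\le(nk)^2$ with $s_t=s$. Fixing letters greedily, find a word $\alpha=a_1\cdots a_t$ with $\frob{S_\alpha}^2\ge s/(mk^2)^t$. Put
\[q=t+1,\qquad K=kq,\qquad Z_a=\sum\nolimits_{l:\,a_l=a}e_le_{l+1}^*,\qquad Y^+=Y\kron I_q+Z.\]
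Then $\norm{Y^+}\le2$. The matrices $Z_a$ are strictly upper triangular, so~\eqref{eq.series} is a finite sum and $\det M_B(Y^+)=(\det M_B(Y))^q$. The $(1,q)$ block of $S(Y^+)$ is exactly $S_\alpha$. Hence $\norm{S(Y^+)}\ge\sqrt s/C$.

\emph{Step 4: from a large norm to a large determinant.} Twist $Y^+$ at size $K$, and consider the $K\times K$ matrix polynomial
\[P(z,w)=H(Y^+(z,w))\,\adj\bigl(M_B(Y^+(z,w))\bigr)\,(e_j\kron I_K).\]
It is covariant on $\C\kron\C^K$ and has polynomially bounded degree. By Step~3,
\[\omega_1\ge\norm{P(1,1)}=|\det M_B(Y^+)|\,\norm{S(Y^+)}\ge\capa(B)^{K/2}\sqrt s/C.\]
By~\eqref{eq.reg2}, the maximum of $|\det P|$ on the unit polydisc is at least $\omega_1^K/C$.

By~\eqref{eq.schur}, $\det P=(\det M_B)^{K-1}\det M_{B'}$, with both matrices evaluated at $Y^+(z,w)$. By~\eqref{eq.up}, $|\det M_B|\le C\capa(B)^{K/2}$ on the polydisc. Combining these facts with~\eqref{eq.newcap} gives
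\[\max_{|z|,|w|\le1}|\det M_{B'}(Y^+(z,w))|\ge(s\capa(B))^{K/2}/C\ge\capa(B')^{K/2}/C.\]
The middle term is positive, so $\capa(B')>0$ by~\eqref{eq.up}.

By~\eqref{eq.grid}, one of the tuples $Y^+(z,w)/(2K^2)$ with $(z,w)\in\Gc_{nK^2}$ is a $\poly(n,m,\gamma)$-witness for $B'$. Approximate all of them, inside the unit ball, to the precision of Lemma~\ref{lem.wit}(ii). Return the one with the largest $|\det M_{B'}|$.
\end{proof}

\subsection{Computing a preconditioner}
Let $P_j$ be the projector onto the first $j$ coordinates. Define tuples of $m+n^2$ matrices by
\[A^{(j)}:=\bigl(P_jA_1,\ldots,P_jA_m,\ ((I-P_j)e_ae_b^*)_{a,b\le n}\bigr),\qquad0\le j\le n.\]
Consecutive tuples differ in one row, and $A^{(n)}$ is $A$ padded with zeros.

\begin{algorithm}[ht]
\caption{Strongly polynomial preconditioning}
\label{alg.main}
\begin{algorithmic}
\STATE \textbf{Given:} a tuple $A$ of $n\times n$ matrices
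\STATE Set $(L,R)\gets(I/n,I)$, a preconditioner for $A^{(0)}$
\FOR{$j=0,\ldots,n-1$}
\STATE From $(L,R)$, compute a witness $Y$ of size $k_0$ for $A^{(j)}$ (Proposition~\ref{prop.p2w})
\STATE From $Y$, compute a witness $Y'$ for $A^{(j+1)}$, or stop and report $\capa(A)=0$ (Proposition~\ref{prop.row})
\STATE From $Y'$, compute a preconditioner $(L,R)$ for $A^{(j+1)}$ (Proposition~\ref{prop.w2p})
\ENDFOR
\RETURN $(L,R)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm.pre}
Algorithm~\ref{alg.main} either reports correctly that $\capa(A)=0$ or returns a $\poly(n,m)$-preconditioner for $A$. It uses $\poly(n,m)$ operations on numbers of polynomial bit length.
\end{theorem}
\begin{proof}
The tuple $A^{(0)}/n$ has norm $1$ and capacity $n^{-n}$, so the initial pair is a preconditioner.

Suppose that $\capa(A)>0$. By Theorem~\ref{thm.det}, some $M_A(Y)$ is invertible. The matrices $(I-P_j)e_ae_b^*$ can reproduce any last $n-j$ block rows, so this same matrix is a value of $M_{A^{(j)}}$. By~\eqref{eq.up}, $\capa(A^{(j)})>0$ for all $j$. A report of zero capacity is therefore correct.

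In every round, $Y$ is a $\gamma_2(n,m+n^2)$-witness, whatever the quality of the preceding preconditioner. So the parameters of $Y'$ and of the new preconditioner are bounded by fixed polynomials in $n,m$, which do not depend on $j$. Each round thus uses $\poly(n,m)$ operations. Each preconditioner is computed from the original entries of $A$ and from a witness with $\poly(n,m)$ bits, so bit lengths do not accumulate either.
\end{proof}

\subsection{From a preconditioner to high accuracy}
It remains to show that a preconditioned tuple can be rounded with almost no change in its capacity.

\begin{lemma}
\label{lem.diam}
Suppose that $\frob{A}\le1$ and $\capa(A)\ge e^{-\gamma}$, and let $0<\eps\le1$. Then there are $L,R$ with $|\det LR|=1$ such that
\[\frob{LAR}^2\le(1+\eps)\,n\capa(A)^{1/n},\qquad\norm{L}\norm{R}\le e^{\poly(n,\gamma,\log(1/\eps))}.\]
\end{lemma}
\begin{proof}
Choose $L,R$ that attain~\eqref{eq.amgm} up to a factor $1+\eps/2$. After unitary changes of basis we may assume that $L=\Diag(e^{l_a})$ and $R=\Diag(e^{-r_b})$, with $\sum_al_a=\sum_br_b$. Put $w_{ab}=\sum_i|(A_i)_{ab}|^2$. Then
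\[\sum\nolimits_{a,b}w_{ab}\le1,\qquad\frob{LAR}^2=\sum\nolimits_{a,b}w_{ab}e^{2(l_a-r_b)}\le2.\]

Since $\capa(A)>0$, the support of $w$ contains a perfect matching. By duality for the assignment problem, some diagonal scaling makes every weight at most $1$, with equality along a permutation $\pi$. That scaling has capacity at most $n^n$ by~\eqref{eq.amgm}. Hence~\eqref{eq.inv} gives $\prod_aw_{a\pi(a)}\ge n^{-n}e^{-\gamma}$, and each factor obeys the same lower bound.

It follows that $l_a-r_{\pi(a)}\le\gamma+n^2$ for every $a$. These differences sum to zero, so $|l_a-r_{\pi(a)}|\le n(\gamma+n^2)$.

Let $\Gamma=n(\gamma+n^2)+\gamma+\log(2/\eps)$. Place the $2n$ numbers $l_a,r_b$ on the line, and shorten to $\Gamma$ every gap between neighbours that exceeds $\Gamma$. No matched pair straddles such a gap, so $|\det LR|$ is unchanged. A positive difference $l_a-r_b$ does not increase. A negative difference that changes remains at most $-\Gamma$. So $\frob{LAR}^2$ increases by at most
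\[e^{-2\Gamma}\le\tfrac{\eps}{2}\,n\capa(A)^{1/n}.\]
Now $\norm{L}\norm{R}\le e^{2n\Gamma}$.
\end{proof}

We finish with the main algorithm of Allen-Zhu et al., which we use only on short numbers.

\begin{theorem}[\cite{aglow}]
\label{thm.aglow}
Let $\hat A$ be a tuple of $m$ matrices of order $n$ whose entries are Gaussian integers of $b$ bits, and suppose that $\capa(\hat A)>0$. Then one can find $X\in\pp_n$ with $f_{\hat A}(X)\le\log\capa(\hat A)+\eps$ in deterministic time $\poly(n,m,b,\log(1/\eps))$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Run Algorithm~\ref{alg.main}. Unless it reports zero capacity, put $A'=LAR$. Let $\eta=2^{-p}$ and $\delta=\eta\eps/(3n)$, and compute an $(\eta,\delta)$-rounding $\hat A$ of $A'$.

Take $L',R'$ from Lemma~\ref{lem.diam} for $A'$, with accuracy $\eps/(6n)$. Then
\[\frob{L'\hat AR'}\le\frob{L'A'R'}+(\delta+n\eta)\norm{L'}\norm{R'}.\]
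For a suitable $p=\poly(n,m,\log(1/\eps))$, this and~\eqref{eq.amgm} give $\capa(\hat A)\le e^{\eps/3}\capa(A')$.

The entries of $\hat A$ have $\poly(n,m,\log(1/\eps))$ bits, and $\capa(\hat A)>0$. Clear denominators and apply Theorem~\ref{thm.aglow} with accuracy $\eps/3$ to obtain $X'$. By Lemma~\ref{lem.round},
\[f_{A'}(X')\le f_{\hat A}(X')+\eps/3\le\log\capa(A')+\eps.\]
By~\eqref{eq.inv}, the matrix $X=RX'R^*$ is an $\eps$-minimiser of $f_A$.
\end{proof}

\begin{remark}
The output also solves the scaling form of the problem. Put $B_i=\Phi_A(X)^{-1/2}A_iX^{1/2}$. Then $\sum_iB_iB_i^*=I$ and $\capa(B)\ge e^{-\eps}$. The matrix $D=\sum_iB_i^*B_i$ has trace $n$. Since~\eqref{eq.amgm} is symmetric under adjoints, $\det D\ge\capa(B)$. So the eigenvalues of $D$ satisfy $\sum_j(\lambda_j-1-\log\lambda_j)\le\eps$, which gives $\frob{D-I}^2=O(\eps)$.
\end{remark}

\begin{remark}
For real data the output can be made real. Replace the last witness $Y'$ by its real form, which is unitarily similar to $Y'\oplus\overline{Y'}$ and is again a witness. The resulting preconditioner is real, and we choose $\hat A$ real. The matrix geometric mean of $X'$ and $\overline{X'}$ is real, and by g-convexity its cost is at most that of $X'$. As $X'$ has short entries, this mean can be approximated to the required accuracy in polynomial time.
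\end{remark}

\section{Application to log-determinant costs and elliptical distributions}
\label{sec.app}
Theorem~\ref{thm.main} extends to sums of log-determinants in several matrix variables. Consider
\begin{equation}
\label{eq.gen}
F(X_1,\ldots,X_r)=\sum_ja_j\log\det\Bigl(B_j+\sum_s\Phi_{js}(X_s)\Bigr)-\sum_sb_s\log\det X_s.
\end{equation}
Here $X_s\in\pp_{m_s}$, the matrix $B_j$ has order $n_j$, and the weights $a_j,b_s$ are positive integers. Each $\Phi_{js}$ is given in the form~\eqref{eq.f} by rectangular matrices, and each $B_j\succeq0$ is given in factored form. Put
\[n=\sum\nolimits_ja_jn_j,\qquad b_0=n-\sum\nolimits_sb_sm_s.\]
If $b_0<0$, then $F$ is unbounded below, as one sees by scaling all variables up.

\begin{corr}
\label{cor.gen}
Suppose that $b_0>0$, or that $b_0=0$ and every $B_j$ vanishes. Then one can find an $\eps$-minimiser of~\eqref{eq.gen}, or report that $\inf F=-\infty$, in strongly polynomial time. The number of operations is polynomial in $n$, the number of data entries and $\log(1/\eps)$.
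\end{corr}
\begin{proof}
We use the block reduction of~\cite{bl}. If $b_0>0$, add a scalar variable $X_0$ of weight $b_0$ and replace $B_j$ by $X_0B_j$. The new cost equals $F(X_1/X_0,\ldots,X_r/X_0)$. So we may assume that $b_0=0$ and $B_j=0$.

The spaces $\bigoplus_s\C^{m_s}\kron\C^{b_s}$ and $\bigoplus_j\C^{n_j}\kron\C^{a_j}$ both have dimension $n$. For each matrix $G$ defining $\Phi_{js}$, and all $\alpha\le a_j$ and $\beta\le b_s$, place $G\kron e_\alpha e_\beta^*$ in block $(j,s)$ of a zero matrix. Call the resulting tuple $A$.

Given $X\in\pp_n$, let $X_s$ be the partial trace over $\C^{b_s}$ of its $s$th diagonal block. Then
\[\Phi_A(X)=\bigoplus\nolimits_j\Bigl(\sum\nolimits_s\Phi_{js}(X_s)\Bigr)\kron I_{a_j}.\]
Fischer's inequality and the concavity of $\log\det$ give $\log\det X\le\sum_sb_s\log\det(X_s/b_s)$. Therefore
\[f_A(X)\ge F(X_1,\ldots,X_r)+\sum\nolimits_sb_sm_s\log b_s,\]
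with equality when $X=\bigoplus_s(X_s/b_s)\kron I_{b_s}$. An $\eps$-minimiser of $f_A$ thus yields one of $F$.
\end{proof}

\begin{example}[Elliptical scatter estimation]
Let $x_1,\ldots,x_\ell\in\mathbb{Q}^p$, and let $X$ be the inverse scatter matrix. For the multivariate $t$ distribution with an integer number $\nu\ge1$ of degrees of freedom, the negative log-likelihood is, up to constants,
\[(\nu+p)\sum\nolimits_i\log(\nu+x_i^TXx_i)-\ell\log\det X.\]
This is one of the g-convex likelihoods of~\cite[\S5]{sh}, and it has $b_0=\ell\nu>0$. Corollary~\ref{cor.gen} minimises it in $\poly(\ell,p,\nu,\log(1/\eps))$ operations for every sample. Tyler's cost is the case $\nu=0$.
\end{example}

\begin{example}[Matrix-valued data]
Let $Z_1,\ldots,Z_\ell$ be $p\times q$ samples from a matrix normal model. After one covariance factor is eliminated, maximum likelihood amounts to minimising
\[p\log\det\Bigl(\sum\nolimits_iZ_i^*XZ_i\Bigr)-q\log\det X,\]
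which has $b_0=0$. Likewise, the S-divergence mean of $B_1,\ldots,B_\ell$ minimises $2\sum_i\log\det(B_i+X)-\ell\log\det X$. Brascamp--Lieb constants with rational exponents are also of the form~\eqref{eq.gen}, with a cost polynomial in the common denominator of the exponents.
\end{example}

\section{Conclusion}
We showed that operator scaling, and with it a broad family of log-determinant costs on HPD matrices, can be solved to high accuracy in deterministic strongly polynomial time. The algorithm avoids following a long path on the manifold. It maintains a nearly maximal determinant and reads off a good starting point from the inverse of the corresponding matrix.

The result has two limits. The polynomials are of high degree, and we have made no numerical experiments or claims of practical speed. Also, the cost is polynomial in the weights of~\eqref{eq.gen} rather than in their logarithms, whereas the algorithms of~\cite{lsw,dr} allow arbitrary weights in their special cases. Removing this restriction would give Brascamp--Lieb constants for exponents written in binary, and our argument does not achieve that.

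\bibliographystyle{plainnat}
\setlength{\bibsep}{2pt}
\end{document}
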